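# Four-manifolds with free fundamental group are standard up to $s$-cobordism

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that a closed oriented smooth 4-manifold with free fundamental group is topologically $s$-cobordant to the connected sum of a simply connected manifold with copies of $S^3\times S^1$. When $b_2\ge 2$ the $s$-cobordism can be made smooth. The main step is that every indefinite unimodular Hermitian form over the group ring of a free group is extended from the integers. It follows that oriented surfaces in $S^4$ with cyclic knot group are topologically unknotted, in every genus.

&nbsp;

Scharlemann [Sc] constructed a smooth manifold $Q$ with a homotopy equivalence to $S^3\times S^1\# S^2\times S^2$ which cannot be deformed to a diffeomorphism. Akbulut [A] proved that $Q$ is standard all the same. This example belongs to a general problem. Let $X$ be a closed connected oriented 4-manifold whose fundamental group $F$ is free of rank $r\ge1$. Surgery on $r$ generating loops gives a simply connected manifold $M$ with the same intersection form, and one asks how far $X$ can be from the model

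$$X_0=\#^r(S^3\times S^1)\,\#\,M .$$

The two need not be diffeomorphic [FS]. One can still hope for an analogue of Wall's theorem [W], that smooth simply connected 4-manifolds with isomorphic forms are smoothly $h$-cobordant. There are two obstacles. First, the $\mathbb Z[F]$-valued intersection form on $\pi_2(X)$ might not be extended from $\mathbb Z$, and then $X$ and $X_0$ are not even homotopy equivalent. Second, there is an invariant of Rohlin type, the one that Scharlemann used.

The first obstacle has been studied mostly for $r=1$. Hambleton and Teichner [HT] found a definite form which is not extended, and showed that a form is extended if $b_2-|\sigma|\ge 6$. In [FHMT] their example was shown to be nonsmoothable, and it was conjectured that the form of a smooth manifold is always extended. Kawauchi [K1], [K2] has published a different argument for the topological splitting when $r=1$; we do not use it. For general $r$ the splitting was known after adding copies of $S^2\times S^2$ [H]. We prove:

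THEOREM 1. *Let $X$ be a closed connected oriented smooth 4-manifold with free fundamental group of rank $r\geq 1$.*

(a) *$X$ is topologically $s$-cobordant to $X_0$. If $r=1$, it is homeomorphic to $X_0$.*

(b) *If $b_2(X)\ge2$, then $X$ is smoothly $s$-cobordant to $X_0$. Such manifolds are classified up to smooth $s$-cobordism by $r$ and the integral intersection form.*

*Part* (a) *also holds for topological $X$ with indefinite intersection form.*

This rests on the following algebraic fact.

THEOREM 2. *Let $F$ be a finitely generated free group and $L$ a nonsingular Hermitian form on a finitely generated free $\mathbb Z[F]$-module. If the integral form $\mathbb Z\otimes_{\mathbb Z[F]}L$ is indefinite, then $L$ is extended from $\mathbb Z$.*

It also settles the topological unknotting conjecture for oriented surfaces. Genus $0$ is due to Freedman and Quinn [FQ], and genus at least $3$ to Conway and Powell [CP], who left genus $1$ and $2$ open.

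COROLLARY. *A closed connected oriented locally flat surface in $S^4$ whose complement has infinite cyclic fundamental group is topologically unknotted.*

We first treat forms over a field, using the Cayley tree of $F$. We then remove denominators one prime at a time, as Seshadri [Se] and Bass [B] did for projective modules. Letting each odd prime be paid for by smaller ones is borrowed from the computation of the Witt group of $\mathbb Q$ in [MH].

*Conventions and quoted results.* For a commutative ring $S$, give $S[F]$ the involution $\bar g=g^{-1}$. A *form* over $S[F]$ is a finitely generated free left module $L$ with a nonsingular Hermitian pairing $\lambda$, linear in the first variable. Let $b(x,y)$ be the coefficient of $1$ in $\lambda(x,y)$. Then $b$ is symmetric and $F$-invariant, and $\lambda(x,y)=\sum_g b(x,gy)\,g$. So a submodule has the same orthogonal complement for $b$ and for $\lambda$. Put $L_0=S\otimes_{S[F]}L$. When $S=\mathbb Z$ we call $L$ odd, even or indefinite if $L_0$ is.

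A *splitting* of $L$ is an $S$-submodule $V$ such that $L$ is the $b$-orthogonal direct sum of the translates $gV$. We then write $L=V[F]$. A form is extended exactly when it has a splitting. The projection $V\to L_0$ is an isometry. Hence any two splittings are related by a unique isometry of $L$ inducing the identity on $L_0$.

We use two kinds of isometries of $V[F]$. If $P\subset V$ is unimodular, the *shift* $D_P(g)$ sends $v\in P$ to $gv$ and fixes the complement of $P$ in $V$. If $y\in V$ and $b(y,y)=0$, the *transvection* $\tau_y(g)$ is

$$x\longmapsto x+\lambda(x,y)(g-g^{-1})\,y .$$

Both make sense for any integral lattice $V$.

We quote the following. Finitely generated projective $\mathbb Z[F]$-modules are free [B]. For a field $k$, submodules of free $k[F]$-modules are free of well-defined rank, the units of $k[F]$ are the elements $\kappa g$ with $\kappa\in k^\times$, and $GL_m(k[F])$ is generated by elementary and diagonal matrices [C1], [C2]. An indefinite unimodular lattice over $\mathbb Z$ is isotropic; it is diagonal if odd, and a sum of copies of $\pm E_8$ and at least one hyperbolic plane if even [MH].

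*Half-spaces.* Until the end of Lemma 3, $L$ is a form over $k[F]$ for a field $k$, and $\perp$ refers to $b$.

Let $T$ be the Cayley tree of $F$. For an oriented edge $e$, let $\bar e$ be its reverse and $T_e$ the set of vertices on the side to which $e$ points. Write $d<e$ if $T_e\subsetneq T_d$; this is equivalent to $\bar e<\bar d$. No element of $F$ carries $e$ to $\bar e$.

Choose a basis of $L$. For $Y\subset F$ let $L(Y)$ be the $k$-span of the translates of the basis by elements of $Y$. A subspace $A$ is a *half-space at $e$* if

$$L(T_e\setminus Y)\subset A\subset L(T_e\cup Y)$$

for some finite $Y$. A change of basis displaces supports by a bounded amount, so this notion does not depend on the basis. The complement $L(Y)^\perp$ is spanned by the translates of the dual basis by elements outside $Y$. By finite-dimensional duality, $A\mapsto A^\perp$ therefore exchanges half-spaces at $e$ and at $\bar e$, reverses inclusions, preserves codimensions, and satisfies $A^{\perp\perp}=A$.

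A *system* is a family of half-spaces $A_e$ with $A_{ge}=gA_e$, and with $A_e\subset A_d$ whenever $d<e$. An example is $A_e=L(T_e)$. The *dual* system is $A^*_e=A_{\bar e}^\perp$. Since there are finitely many orbits of edges, we have:

(1) *Given $x\in L$ and a vertex $v$, we have $x\in A_d$ for all but finitely many edges $d$ pointing towards $v$.*

Suppose $A,A'$ are systems and $u\in A'_f\setminus A_f$. By (1) there is a minimal edge $e\le f$ with $u\notin A_e$. Thus:

(2) *If $A'\not\subset A$, there are $e$ and $u\in A'_e\setminus A_e$ such that $u\in A_d$ for all $d<e$.*

Call two self-dual systems $A,A''$ *adjacent* if they agree off the orbits of some $e$ and $\bar e$, one of $A_e,A''_e$ is a hyperplane in the other, and $A''_f\subset A_d$ whenever $d<f$. Taking complements shows that this relation is symmetric.

LEMMA 1. *Self-dual systems exist, and any two are joined by a chain of adjacent ones.*

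*Proof.* The intersection of a system with its dual satisfies $A\subset A^*$. Among systems with this property, choose one minimizing $\sum\dim A^*_e/A_e$, summed over orbits of edges. If $A\ne A^*$, apply (2) with $A'=A^*$, and replace each $A_{ge}$ by $g(A_e+ku)$. The result is a system. It is contained in its dual, because $u\perp A_{\bar e}$ and $A_{\bar e}$ has not changed. This contradicts minimality.

Now let $A\ne A'$ be self-dual. Then $A'\not\subset A$, so we may take $e,u$ as in (2). Put

$$A''_{ge}=g(A_e+ku),\qquad A''_{g\bar e}=g(A_{\bar e}\cap u^\perp),$$

and leave the other half-spaces unchanged. Let $d<f$. By (2), $A''_f\subset A_d$. To get $A''_f\subset A''_d$ it remains to see that $A''_f\perp hu$ when $d=h\bar e$. In that case $\bar f<he$, so $hu\in A_{\bar f}=A_f^\perp$. If moreover $f=ge$, then $gu\in A'_f\subset A'_d=(A'_{he})^\perp$, so $gu\perp hu$.

Hence $A''$ is a self-dual system adjacent to $A$. Passing from $A$ to $A''$ lowers $\sum_f\dim A'_f/(A'_f\cap A_f)$. Indeed the term for $e$ drops by one, and the term for $\bar e$, which equals $\dim (A_e+A'_e)/A'_e$, is unchanged. Induction finishes the proof. □

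The *radical* of a self-dual system is the span of the finite-dimensional spaces $K_e=A_e\cap A_{\bar e}$. It is a finitely generated submodule, and it is totally isotropic. For $K_e\perp K_e$, and two distinct edges can be oriented so that $d<f$, giving $K_f\subset A_d\perp K_d$.

*Forms over a field.* Let $I\subset L$ be a finitely generated submodule. Then $I^\perp$ is the kernel of a map to a free module, so it is a direct summand. If $I$ is totally isotropic, then $I^{\perp\perp}$ is a totally isotropic summand containing $I$.

A splitting $V$ defines a self-dual system $A_e=\bigoplus_{g\in T_e}gV$ with zero radical. Conversely, let $A$ be self-dual with zero radical. Then $L=A_e\oplus A_{\bar e}$, since this sum contains $L(Y)$ for a cofinite $Y$ and has zero complement. The half-spaces of the edges leaving a vertex $g$ are mutually orthogonal; let $V_g$ be the complement of their sum. For a ball in $T$, the module $L$ is the orthogonal sum of the $V_g$ in the ball and the $A_e$ for edges leaving it. By (1), $L=\bigoplus V_g$. So $A$ comes from a unique splitting, namely $V_1$.

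LEMMA 2. *Every form over $k[F]$ has a splitting. It can be chosen to contain any given basis of a totally isotropic summand.*

*Proof.* We use induction on the rank. Let $y_1,\dots,y_m$, with $m\ge1$, be such a basis, and choose $x_i$ with $\lambda(x_i,y_j)=\delta_{ij}$. Since $F$ has no element of order two, every Hermitian matrix over $k[F]$ is a constant matrix plus one of the form $a+a^*$. So after adding combinations of the $y_j$ to the $x_i$, all $\lambda(x_i,x_j)$ lie in $k$. The $x_i,y_i$ then span a splitting of an orthogonal summand, and we apply induction to its complement.

If $L$ has no nonzero totally isotropic summand, then the system given by Lemma 1 has zero radical, and so comes from a splitting. □

*Moving between splittings.* Now let $k=\mathbb F_p$. For a splitting $W$ of dimension $n$, let $\Gamma_W$ be the group generated by the shifts $D_P(g)$ and, if $n=2$, also by the transvections $\tau_y(g)$. It is normalized by the orthogonal group of $W$.

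LEMMA 3. *$\Gamma_W$ acts transitively on the splittings of $L$.*

*Proof.* Call $V'$ *equivalent* to $V$ if $V'\in\Gamma_VV$. This is an equivalence relation, because $\Gamma_{\gamma V}=\gamma\Gamma_V\gamma^{-1}$. We show by induction on $n$ that there is only one class.

(a) *Let $0\neq y\in W$ be isotropic. An isometry $u$ which fixes $y$, and induces the identity on $L_0$ and on $(k[F]y)^\perp/k[F]y$, lies in $\Gamma_W$.*

Write $W=\langle x,y\rangle\perp W_1$ with $b(x,y)=1$. Isometries fixing $y$ and inducing the identity on the quotient have the form

$$u(x)=x+z+cy,\qquad u(w)=w-\lambda(w,z)y\quad(w\in W_1[F]),$$

with $z\in W_1[F]$ and $c\in k[F]$. The composite $u'u$ has parameters

$$\bigl(z+z',\ c+c'-\lambda(z,z')\bigr).\tag{3}$$

For $z_0\in W_1$ let $W_1'=\{w+b(w,z_0)y: w\in W_1\}$. Then $u_{z_0,g}=D_{W_1'}(g)D_{W_1}(g)^{-1}$ is of this form, with $z=(g-1)z_0$. Our $u$ has $z$ and $c$ of augmentation zero. Multiplying by elements $u_{z_0,g}$, we may assume $z=0$. Then $c+\bar c=0$, so $c$ is a combination of elements $g-g^{-1}$, and $u$ is a product of transvections $\tau_y(g)$. If $n=2$ we are done.

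Let $n\ge3$. Unless $p=2$ and $n=3$, there is an isometry $u'$ of $W$ of the above form with $0\ne z'\in W_1$. (For $p=2$ take $z'$ isotropic.) Choose $z_0$ with $b(z_0,z')=1$. By (3), the commutator of $u'$ and $u_{z_0,g}$ is $\tau_y(g)^{\pm1}$. If $p=2$ and $n=3$, take $z_0\ne0$; then (3) gives $u_{z_0,g}^2=\tau_y(g)$. In both cases $\tau_y(g)\in\Gamma_W$.

(b) *Two splittings $V,V'$ containing the same isotropic vector $y\ne0$ are equivalent.*

Write $V=\langle x,y\rangle\perp V_1$. Both $V$ and $V'$ induce splittings of $(k[F]y)^\perp/k[F]y\cong V_1[F]$. By induction an element of $\Gamma_{V_1}$ carries the first to the second. Extended by the identity on $x$ and $y$, it lies in $\Gamma_V$; for transvections this uses (a). So we may assume the induced splittings agree. The isometry which takes $V$ to $V'$ and induces the identity on $L_0$ then satisfies the hypotheses of (a).

(c) *Let $J\ne0$ be a totally isotropic summand. All splittings containing a member of a basis of $J$ lie in one class $c(J)$. If $J\subset J'$, then $c(J)=c(J')$.*

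By (b) and Lemma 2, each member of a basis determines a class, and members of the same basis determine the same class. Multiplying a member by a unit $\kappa g$ does not change its class, since $gV=D_V(g)V$. Two bases related by an elementary matrix have a member in common. As elementary and diagonal matrices generate $GL_m(k[F])$, the first assertion follows. For the second, extend a basis of $J$ to one of $J'$.

(d) Assign a class to each self-dual system. If its radical $K$ is zero, take the class of its splitting. Otherwise take $c(K^{\perp\perp})$. By Lemma 1 it suffices to show that adjacent systems $A,A''$ receive the same class. Orient $e$ so that $A''_e=A_e+ku$.

Suppose first that $A$ comes from a splitting $V$. After a translation, $e$ runs from $1$ to a vertex $t$. Since $u\in A_d$ for all $d<e$, we have $u\in V\oplus A_e$, and we may take $u\in V$. If $b(u,u)\ne0$, then $A''$ comes from the splitting $D_{ku}(t^{-1})V$. If $b(u,u)=0$, then $u$ lies in the radical of $A''$, so the class of $A''$ is $c(k[F]u)$, which is the class of $V$.

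By symmetry, it remains to treat the case where both radicals are nonzero. We claim that they share a nonzero vector $v$. Both classes then equal $c((k[F]v)^{\perp\perp})$.

The spaces $K_f$ and $K''_f$ agree off the orbits of $e$ and $\bar e$, and $K_e\cap u^\perp\subset K_e''$. If the claim fails, the radical of $A$ is therefore generated by a vector $y\in K_e$ with $b(y,u)\ne0$, and $K_e=ky$. Let $a+\kappa u\in K''_e$, with $a\in A_e$. Pairing with $y$ gives $\kappa=0$, so $a\in K_e\cap u^\perp=0$. Thus $A''$ has zero radical, a contradiction. □

*Removing a prime.* Let $S\subset\mathbb Q$ be a subring, $p$ a prime not invertible in $S$, and $L$ a form over $S[F]$. An *envelope of level $j$* is an $S$-lattice $N$ in a splitting of $L\otimes\mathbb Q$, such that $L\subset N[F]$ and the pairing $B=p^jb$ is $S$-valued on $N$. We note three things.

- An envelope of level $0$ is a splitting of $L$. For $N[F]$ pairs integrally with $L$, and $L$ is nonsingular.
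- If $L\otimes S[1/p]$ has a splitting $N'$, then $L$ has an envelope $N$ with $N[1/p]=N'$, since $L$ is finitely generated.
- An envelope can be enlarged until it is *maximal* among lattices on which $B$ is $S$-valued.

Let $W$ be the quotient of $N/pN$ by the radical of $B$. Call $N$ *flexible* if every generator of $\Gamma_W$ is induced by an isometry of $N[F]$.

LEMMA 4. *If $N$ is a flexible envelope of level $j\ge1$, there is an envelope of level $j-1$ isometric to a lattice between $pN$ and $N$.*

*Proof.* The image $I$ of $L$ in $W[F]$ is totally isotropic, since $p^j\lambda$ is divisible by $p$ on $L$. By Lemma 2 some splitting of $W[F]$ contains a basis of $I^{\perp\perp}$. By Lemma 3 there are then $\gamma\in\Gamma_W$ and a totally isotropic subspace $I_0\subset W$ with $I\subset\gamma(I_0[F])$. Lift $\gamma$ to an isometry $\tilde\gamma$ of $N[F]$, and let $N'\subset N$ be the preimage of $I_0$. Then $B$ is divisible by $p$ on $N'$, and $\tilde\gamma N'$ is the required envelope. □

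For an odd prime $p$, let $S_p$ be the ring obtained from $\mathbb Z$ by inverting the odd primes less than $p$. A lattice over $S_p$ is *odd* if some $B(x,x)$ is not divisible by $2$.

LEMMA 5. *Suppose that $N\otimes\mathbb Q$ is isotropic. Then $N$ is flexible in each of the following cases:*

(i) *$S=\mathbb Z_{(2)}$, $p=2$, and $N$ is maximal;*

(ii) *$p$ is odd, $S=S_p$, and $N$ is maximal and odd;*

(iii) *$S=\mathbb Z$, $p=2$, and $(N,B)$ is odd, unimodular and of even rank.*

*Proof.* A shift $D_P(g)$ lifts if $P$ is the reduction of a unimodular sublattice of $(N,B)$. A transvection $\tau_y(g)$ lifts if $y$ is, up to a scalar, the reduction of an isotropic vector.

If $N$ is maximal and $y\in N$ is primitive and isotropic, then $B(y,N)=S$. Otherwise we could adjoin $y/q$ for some prime $q$. So

$$N=\langle x,y\rangle\perp N_1,\qquad B(x,y)=1,\quad B(x,x)\in\{0,1\}.\tag{4}$$

If $N$ is odd we can take $B(x,x)=1$, by adding an odd vector of $N_1$ to $x$ if necessary.

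(i) Since $S$ is local, every nondegenerate $P\subset W$ lifts to a unimodular sublattice. Suppose $\dim W=2$, so that $W$ is spanned by $x$ and $y$. If $B(x,x)=1$, the only nonzero isotropic vector of $W$ is $y$. If $B(x,x)=0$, they are $x$, $y$ and $x+y$, and only the last needs attention. Put $s=g+g^{-1}$ and $\delta=g-g^{-1}$. Since $s^2-\delta^2=4$, the map

$$x\mapsto (s+1)x+\delta y,\qquad y\mapsto \tfrac13\delta x+\tfrac13(s-1)y,$$

extended by the identity on $N_1$, is an isometry. It reduces to $\tau_{x+y}(g)$.

(ii) Take (4) with $B(x,x)=1$. If $\dim W=2$, its isotropic lines are spanned by $y$ and $2x-y$, so transvections lift.

Every $P$ has an orthogonal basis, so it remains to lift the line through a vector $\ell\in W$ of nonzero square. The isotropic vectors $y$ and $2x+2z-(1+B(z,z))y$, for $z\in N_1$, span $W$. So some primitive isotropic vector is not orthogonal to $\ell$ modulo $p$, and we choose (4) so that it is $y$. After scaling, $\ell$ is represented by a vector $x+2z+\beta y$ with $z\in N_1$, whose square is

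$$1+4B(z,z)+2\beta .$$

This is congruent modulo $p$ to an odd integer $a$ with $|a|<p$. Changing $\beta$ by a multiple of $p$, we can make it equal to $a$. As $a$ is a unit of $S_p$, the vector spans a unimodular sublattice.

(iii) The lattice has an orthogonal basis of vectors of square $\pm1$, and both signs occur. If its rank is $2$, the sum of the basis vectors lifts the only nonzero isotropic vector of $W$.

A nondegenerate subspace of $W$ which is not alternating has an orthogonal basis. If $P$ is alternating, then $P^\perp$ is not, and $D_P(g)=D_W(g)D_{P^\perp}(g)^{-1}$. So again it suffices to lift vectors of nonzero square. Represent such a vector by $\ell\in N$ with coordinates $0$ and $1$. An odd number of them equal $1$ and the rank is even, so the coordinates are not all equal. Hence there are basis vectors $e,f$, of squares $1$ and $-1$, at which the coordinates of $\ell$ differ. Then $\ell+2\beta(e+f)$ has square $B(\ell,\ell)\pm4\beta$, which is $\pm1$ for a suitable integer $\beta$. □

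*Proof of Theorem 2.* Every splitting of $L\otimes\mathbb Q$ is isometric to $L_0\otimes\mathbb Q$, and so is isotropic.

Suppose first that $L$ is odd. By Lemma 2, $L\otimes\mathbb Q$ has a splitting, so $L\otimes\mathbb Z_{(2)}$ has an envelope. Enlarge it to a maximal one, and lower its level by Lemmas 5(i) and 4. Repeating this, we reach level $0$. Thus $L\otimes\mathbb Z_{(2)}$ has a splitting. A change of basis involves only finitely many denominators, so $L\otimes S_p$ has a splitting for all large primes $p$.

Let $p<p'$ be consecutive odd primes, and suppose $L\otimes S_{p'}$ has a splitting. Since $S_{p'}=S_p[1/p]$, the form $L\otimes S_p$ has an odd envelope. Oddness is preserved both by enlarging and by Lemma 4. So Lemma 5(ii) lets us descend to level $0$, and $L\otimes S_p$ has a splitting. Since $S_3=\mathbb Z$, this proves the odd case.

Now suppose that $L$ is even. By Lemma 2, $L/2L$ has a splitting $W\cong L_0/2L_0$, which is alternating. Choose a Lagrangian subspace $J\subset W$ containing the class of a vector $v\in L_0$ of square $2$. Let $L'\subset L$ be the preimage of $J[F]$, with the pairing $\lambda/2$.

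The quotient $L/L'$ is finitely generated and free over $\mathbb F_2[F]$. By Schanuel's lemma $L'$ is finitely generated and projective, hence free. It is nonsingular, because $2L\subset L'$ and $J[F]^\perp=J[F]$. It is indefinite and of even rank, as $L$ is. It is odd, because a vector of $L_0$ congruent to $v$ modulo $2$ has square $2$ modulo $4$.

By the odd case $L'$ has a splitting $N'$. Then $N=\frac12N'$ is an envelope of $L$ of level $1$ for $p=2$, and $(N,2b)$ is isometric to $L'_0$. Lemmas 5(iii) and 4 give an envelope of level $0$. □

*Definite manifolds.* For a closed oriented 4-manifold $X$ with fundamental group $F$, the module $L=\pi_2(X)$ is stably free and its intersection pairing is nonsingular [HKT]. So it is a form over $\mathbb Z[F]$. For a subgroup $F'$ of finite index, $L_{F'}=\mathbb Z\otimes_{\mathbb Z[F']}L$ is the intersection lattice of the corresponding cover. In particular $L_0=H_2(X)$.

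Suppose $X$ is smooth and positive definite. The rank and signature of $L_{F'}$ are both multiplicative in the index, so every finite cover is positive definite. By Donaldson's theorem [D], which holds for any fundamental group, every $L_{F'}$ is a standard lattice $\mathbb Z^m$. This use of finite covers comes from [FHMT].

LEMMA 6. *Let $L$ be a form over $\mathbb Z[F]$. If $L_{F'}$ is standard and positive definite for every normal subgroup $F'$ of finite index, then $L$ is extended.*

*Proof.* Assume $L\ne0$, and let $G$ be the Gram matrix of a basis. Let $\rho\ge1$ bound the word lengths occurring in $G$. Let $C$ be the sum of the absolute values of all coefficients of $G^{-1}$.

The lattice $L_{F'}$ has a basis indexed by the basis of $L$ and the vertices of the graph $T/F'$. The inverse of its Gram matrix has operator norm at most $C$. Hence a vector $x$ of square $1$ has at most $C$ nonzero coordinates. Its support cannot be divided into two parts at distance more than $\rho$, since $x$ is not a sum of two orthogonal nonzero vectors. So the support lies in a ball of radius $C\rho$.

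By residual finiteness, choose $F'$ with no nontrivial element of length at most $(2C+1)\rho$. Then $x$ lifts to $\tilde x\in L$ with $b(\tilde x,\tilde x)=1$. Passing to deep finite quotients also shows that $b$ is positive definite on $L$. For $g\ne1$ we have $g\tilde x\ne\pm\tilde x$, so the Cauchy–Schwarz inequality forces the integer $b(\tilde x,g\tilde x)$ to vanish. Thus $\lambda(\tilde x,\tilde x)=1$.

The complement of $\tilde x$ is a form of smaller rank. It satisfies the same hypothesis, since an orthogonal summand of a standard lattice is standard. We conclude by induction. □

*Proof of Theorem 1.* We use the following case of [HKT, Theorem C]. Two closed oriented 4-manifolds with free fundamental group $F$ are topologically $s$-cobordant if they have isometric forms over $\mathbb Z[F]$ and equal Kirby–Siebenmann invariants.

By Theorem 2 and Lemma 6, the form of $X$ is extended, and so it is isometric to that of $X_0$. Surgery on loops preserves the Kirby–Siebenmann invariant. This gives the $s$-cobordism in (a). For $r=1$ it is a product [FQ].

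For (b), fix one smooth simply connected manifold $M$ with the given intersection form. Choose it to be a sum of copies of $S^2\times S^2$ if the form is even of signature zero. It suffices to show that every $X$ with this form and this $r$ is smoothly $s$-cobordant to the resulting $X_0$.

Let $Z$ be a topological $s$-cobordism between them. By [KS], the smooth structure on $\partial Z$ extends over $Z$ if the relative Kirby–Siebenmann class in

$$H^4(Z,\partial Z;\mathbb Z_2)\cong H_1(X_0;\mathbb Z_2)$$

vanishes. Attaching the mapping cylinder of a homeomorphism $f$ of $X_0$ adds to this class the Casson–Sullivan invariant $cs(f)$, which is the relative class of the cylinder. So we need every element of $H_1(X_0;\mathbb Z_2)$ to occur as some $cs(f)$.

If $M$ is a sum of copies of $S^2\times S^2$, this is Galvin's theorem [G, Theorem 1.1]: every class is realized on a smooth orientable manifold with an $S^2\times S^2$ summand. It is the topological counterpart of the self-equivalence obtained from [Sc] and [A].

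Otherwise the form of $M$ is diagonal of rank at least two, or it has a summand $\pm E_8$. By Freedman's classification [FQ], $M$ is then homeomorphic to a sum $M'\#M''$ in which both summands have nonzero Kirby–Siebenmann invariant. Let $\gamma$ be a loop in $Y=\#^r(S^3\times S^1)$. Pushing the summand $M'$ once around $\gamma$ defines a homeomorphism $f$ of $X_0$ which acts trivially on $H_1$.

The mapping torus $T_f$ is obtained from the smooth manifold $Y\times S^1$ by replacing the neighborhoods of two circles. The circles lie in the classes $\gamma+[S^1]$ and $[S^1]$, and the replacements are the products of $S^1$ with punctured $M'$ and punctured $M''$. So the Kirby–Siebenmann class of $T_f$ is dual to the sum of the two circles, which is $\gamma$. This class is also the image of $cs(f)$ under the injection $H_1(X_0;\mathbb Z_2)\to H_1(T_f;\mathbb Z_2)$. Hence $cs(f)=\gamma$. □

*Proof of the Corollary.* Let $\Sigma$ be such a surface, of genus $g\ge1$, with exterior $E$. Write $F=\langle t\rangle$. By [CP], the module $H_2(\tilde E)$ of the infinite cyclic cover is free. By [CP, Theorem 1.4], its Hermitian pairing and the genus determine $\Sigma$ up to topological isotopy. So it suffices to show that the pairing depends only on $g$.

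Write $\partial E=\Sigma\times S^1$, with $\pi_1(\Sigma\times\mathrm{pt})$ mapping trivially to $\pi_1(E)$. Let $\mathcal H$ be a handlebody bounded by $\Sigma$. The closed manifold $E\cup(\mathcal H\times S^1)$ has fundamental group $F$ and $b_2=2g$. Let $L$ be its form. Since $H_2(\tilde E)$ is free, the sequence of the pair of covers gives

$$0\to H_2(\tilde E)\to L\to H_2(\mathcal H,\Sigma)=\mathbb Z^g\to0,$$

where $t$ acts trivially on $\mathbb Z^g$. So $H_2(\tilde E)$ is the preimage of a summand $J\subset L_0$ of rank $g$. This summand is totally isotropic, because its classes come from $E\subset S^4$. Hence $L_0$ is indefinite, and $L=L_0[F]$ by Theorem 2.

Extend a basis $e_1,\dots,e_g$ of $J$ by vectors $f_i$ with $b(e_i,f_j)=\delta_{ij}$ and $b(f_i,f_j)=c_i\delta_{ij}$. Then $H_2(\tilde E)$ has the basis $e_i$, $f_i'=(t-1)f_i+c_ie_i$. These satisfy

$$\lambda(e_i,e_j)=\lambda(f_i',f_j')=0,\qquad\lambda(f_i',e_j)=(t-1)\delta_{ij}. \qquad\square$$

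*Remark* 1. The example of [HT] shows that indefiniteness cannot be dropped from Theorem 2, nor smoothness from the definite case of Theorem 1. For $r\ge2$ we obtain only an $s$-cobordism, because the proof of the topological $s$-cobordism theorem in [FQ] does not cover nonabelian free groups.

*Remark* 2. The proof of Theorem 1(b) needs $b_2\ge2$ only to produce the homeomorphisms $f$. It does not decide whether the $s$-cobordism can be smoothed when $b_2\le1$. That case contains the question of a fake $S^3\times S^1$ detected by Rohlin's theorem.

*Remark* 3. Splittings can be well hidden even in rank two. Put $s=t+t^{-1}$. The form with matrix

$$\begin{pmatrix}s+s^2&1+2s\\1+2s&4\end{pmatrix}$$

is hyperbolic by Theorem 2. Its evident isotropic vectors $(2,-s)$ and $(2,-1-s)$ do not belong to any basis. One that does is $(t^{-1}+1-t-2t^2,\ t^3+t^2+t-t^{-1}-t^{-2})$.
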